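# Ulam's method for real-analytic hyperbolic attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ulam's method replaces a dynamical system by a finite Markov chain on the cells of a grid, and estimates the physical invariant measure by a stationary vector of that chain. For dissipative hyperbolic diffeomorphisms, the published convergence proofs need either Markov partitions or added noise. We prove that the unmodified scheme, on ordinary cubical grids, converges to the SRB measure of every real-analytic Anosov diffeomorphism of the two-torus, and of every real-analytic hyperbolic attractor in $\mathbb R^d$ with one unstable direction. No genericity or large expansion is assumed, and no mesh size is excluded. The proof uses entropy in place of a Lasota–Yorke inequality.

## 1. Introduction

The long-term statistics of Lebesgue-typical orbits near a hyperbolic attractor of a map $T$ are described by its Sinai–Ruelle–Bowen (SRB) measure $\mu$. This measure is usually singular and has no closed form. A common way to compute it goes back to Ulam [24]. One covers the attractor by small cubes $I_i$, forms the matrix
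$$P_{ij}=\frac{m(I_i\cap T^{-1}I_j)}{m(I_i)},\tag{1.1}$$
where $m$ is Lebesgue measure, and takes a stationary vector of $P$. In this setting, Ulam's conjecture asserts that the result converges to $\mu$ as the cubes shrink.

For expanding maps there is an extensive theory. Li [19] treated Lasota–Yorke maps. His result was extended to maps with weak expansion by Blank and Keller [3], and to higher dimensions by Ding and Zhou [9]. Bose, Froyland, González-Tokman and Murray [5] extended it to maps with holes, using the perturbation theorem of Keller and Liverani [16]. All of this work uses the fact that averaging over cells respects bounded variation. For general maps the conjecture is false [2].

For hyperbolic diffeomorphisms, averaging over a cube mixes the stable direction, along which $\mu$ is rough, with the unstable direction, along which it is smooth. Convergence has been proved only for modified schemes. Froyland [11] used Markov partitions in place of grids. Kifer [18], Dellnitz and Junge [8], and Blank, Keller and Liverani [4] added noise on a scale larger than the mesh. The last of these papers shows that the unmodified matrix can have large spurious eigenvalues, and lists the unmodified scheme among its open questions. Crimmins and Froyland [7] discuss the practical cost of these modifications and develop Fourier schemes instead, keeping (1.1) as a non-rigorous comparison.

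Our main result, Theorem 3.1, proves convergence of the unmodified scheme for all real-analytic Anosov diffeomorphisms of $\mathbb T^2$, and for all real-analytic hyperbolic attractors in $\mathbb R^d$ with one unstable direction.

The difficulty is that the noise in Ulam's chain depends on the position of the orbit relative to the grid, which we call its *phase*. The phases are in turn produced by earlier noise, so the chain could conceivably sustain a bias. We show that a bias would survive averaging the phases along the second derivative of the unstable curves, then along the third, and so on. For analytic maps, a bias that survives all these averages forces an arithmetic relation between the map and the grid, which we call a *resonance*. Resonance is impossible in $\mathbb R^d$. On $\mathbb T^2$ it forces an Anosov map to preserve a density, and that case has a short direct proof.

Several ideas come from earlier work. The study of random perturbations through shadowing orbits is due to Kifer [17]. Producing a new direction of invariance by comparing nearby typical orbits is inspired by the high entropy method of Einsiedler and Katok [10] and the exponential drift of Benoist and Quint [1]. Lemma 5.7 is a version of the principle that repeated convolution raises dimension to one, due to Lindenstrauss, Meiri and Peres [20]; see also [12, 23].

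Section 2 describes the class of attractors and defines resonance. Section 3 states the main result, and Section 4 gives examples. The proofs are in Section 5.

## 2. Hyperbolic attractors with one unstable direction

Let $M=\mathbb T^p\times\mathbb R^{d-p}$, where $\mathbb T=\mathbb R/\mathbb Z$ and $0\le p\le d$. The Euclidean norm is denoted by $\|\cdot\|$.

**Definition 2.1.** Let $T$ be a real-analytic diffeomorphism from an open subset of $M$ onto its image, and let $K$ be a compact subset of its domain with $T(K)\subset\operatorname{int}K$. We call $\Lambda=\bigcap_{n\ge0}T^nK$ an *analytic attractor* if it is hyperbolic and topologically transitive, and $\dim E^u=1$.

Fix a smooth adapted metric $|\cdot|$. For $x\in\Lambda$ and $n\in\mathbb Z$, let $\lambda_n(x)$ be the norm of $DT^n$ on $E^u_x$. Then $1<\lambda_-\le\lambda_1\le\lambda_+$ for some constants $\lambda_\pm$. We say that $\Lambda$ has *constant multipliers* if $\lambda_n(x)^{1/n}$ takes the same value at all periodic points $x=T^nx$.

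We use bounded distortion and the following standard facts [6, 14, 21].

* **(H1)** For small $\beta$, every two-sided $\beta$-pseudo-orbit in $K$ stays within $C\beta$ of a unique orbit in $\Lambda$. Points of $\Lambda$ whose backward orbits stay close lie on one local unstable manifold. Unstable manifolds are contained in $\Lambda$.
* **(H2)** Local stable holonomies between unstable arcs are uniformly bi-Lipschitz. Given a periodic orbit, every sufficiently long unstable arc meets its local stable manifold.
* **(H3)** The SRB measure $\mu$ is the unique equilibrium state of $-\log\lambda_1$, whose pressure is zero. Hence, if $\phi$ is a sufficiently small positive multiple of a Lipschitz function with negative $\mu$-mean, then $\phi-\log\lambda_1$ has negative pressure. In that case
$$\int\exp\Big(\sum_{i=0}^{n-1}\phi\circ T^i\Big)\le Ce^{-cn},\tag{2.1}$$
where the integral is over any unstable arc of bounded length. If $\Lambda=M$, the same bound holds for the integral over $M$.

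### 2.1. Affine parameters and resonance

Let $V$ be the set of nonzero vectors in $E^u$, and $V_1$ the set of unit vectors. Unstable manifolds carry invariant affine parameters [15]. That is, for $v\in V$ based at $x$ there is a smooth parametrization $\gamma_v:\mathbb R\to W^u(x)$, depending continuously on $v$, with $\gamma_v(0)=x$ and $\gamma_v'(0)=v$. Writing $u_tv=\gamma_v'(t)$, these satisfy
$$T\circ\gamma_v=\gamma_{DTv},\qquad \gamma_{\kappa u_\rho v}(t)=\gamma_v(\rho+\kappa t).\tag{2.2}$$
Thus $u_t$ is a flow on $V$ commuting with $DT$, and $u_t(\kappa v)=\kappa u_{\kappa t}v$. The Taylor coefficient $g_a(v)=\gamma_v^{(a)}(0)/a!\in\mathbb R^d$ is homogeneous of degree $a$ in $v$.

**Lemma 2.2.** *Each $\gamma_v$ is real-analytic on $\mathbb R$. After multiplying the adapted metric by a constant, $\|g_a(v)\|\le(|v|/2)^a$ for all $a\ge1$.*

*Proof.* Let $|v|\le1$, and put $x_i=T^ix$, $v_i=DT^iv$ for $i\le0$. We look for a complex backward orbit $x_i+tv_i+z_i$ with $\|z_i\|\le C|tv_i|^2$. If $N_l$ is the nonlinear part of $T$ at $x_l$, the equation to be solved is
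$$z_i=\sum_{l<i}DT^{i-l-1}(x_{l+1})\,N_l(tv_l+z_l).$$
Since $\dim E^u=1$, we have $\|DT^{i-l-1}(x_{l+1})\|\le C|v_i|/|v_l|$. So for $t$ in a small fixed complex disc, the right side is a contraction in the norm $\sup_i\|z_i\|/|v_i|^2$. Its fixed point is bounded and holomorphic in $t$. For real $t$ it gives the backward orbit of $\gamma_v(t)$, by (2.2). Cauchy's estimates give the bound, and (2.2) extends analyticity to $\mathbb R$. ∎

For $w\in V_1$ and $\mathbf k=(k_0,\dots,k_n)\in(\mathbb Z^d)^{n+1}$, put
$$\Theta(t)=\sum_{i=0}^nk_i\cdot\big(T^i\gamma_w(t)-T^i\gamma_w(0)\big),$$
with the curves lifted to $\mathbb R^d$. Its Taylor coefficients are $\vartheta_a=\sum_ik_i\cdot g_a(DT^iw)$.

**Definition 2.3.** An analytic attractor is *resonant* if there are $\delta,H>0$ such that, for every sufficiently large $n$, some $w$ and some $\mathbf k$ with all $\|k_i\|_\infty\le H$ satisfy
$$|\vartheta_1|\ge e^{\delta n},\qquad|\vartheta_a|\le e^{-a\delta n}\quad\text{for all }a\ge2.\tag{2.3}$$

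**Lemma 2.4 (Resonant attractors).** *Suppose that $\Lambda$ is resonant. Then:*

1. *$M\ne\mathbb R^d$;*
2. *$\Lambda$ has constant multipliers;*
3. *if $\Lambda=M=\mathbb T^2$, then $T$ preserves an absolutely continuous probability measure.*

The proof is given in §5.5.

## 3. Ulam's method for hyperbolic attractors

### 3.1. The Ulam scheme

Divide $M$ into a grid of cubes of side $\epsilon$, with arbitrary origin and with $1/\epsilon\in\mathbb N$ if $p>0$. Let $I_i$ be the cubes contained in $K$. For small $\epsilon$ they cover $T(K)$, so the matrix (1.1) is stochastic. An *Ulam measure* is a measure
$$\mu_\epsilon(E)=\sum_i\pi_i\,\frac{m(E\cap I_i)}{m(I_i)},$$
where $\pi$ is any probability vector with $\pi P=\pi$. We say that *Ulam's method converges* if $\mu_\epsilon\to\mu$ weak-* as $\epsilon\to0$, for every choice of origins and stationary vectors.

### 3.2. Statement of the main result

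**Theorem 3.1.** *Ulam's method converges for every analytic attractor that is not resonant. Moreover, it converges for:*

* *(I) every real-analytic Anosov diffeomorphism of $\mathbb T^2$;*
* *(II) every analytic attractor in $\mathbb R^d$;*
* *(III) every analytic attractor that does not have constant multipliers.*

The proof is in §5.2. For (I), it uses the following lemma, proved in §5.6.

**Lemma 3.2 (Invariant densities).** *Ulam's method converges for a real-analytic Anosov diffeomorphism of $\mathbb T^2$ that preserves an absolutely continuous probability measure.*

## 4. Examples

### 4.1. Perturbed cat maps

Let $A$ be a hyperbolic automorphism of $\mathbb T^2$ and $\varphi:\mathbb T^2\to\mathbb R^2$ a trigonometric polynomial. Part (I) applies to $T(x)=Ax+\beta\varphi(x)$ for every $\beta$ for which $T$ is an Anosov diffeomorphism. A map of this kind is used in the numerical experiments of [7].

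If $\varphi$ is parallel to the stable eigenvector of $A$ and $\beta$ is small, then $T$ has constant multipliers, although it is typically dissipative. So (I) does not follow from (III) and Lemma 3.2.

### 4.2. Attractors in Euclidean space

A hyperbolic attractor of a planar diffeomorphism is either a periodic sink or has $\dim E^u=1$. Part (II) therefore covers every nontrivial real-analytic hyperbolic attractor in the plane. Examples are obtained by approximating a smooth map with a Plykin attractor by a polynomial map in the $C^1$ topology.

Part (II) also covers the Smale–Williams solenoid
$$(\alpha,z)\mapsto\big(2\alpha,\ \tfrac1{10}z+\tfrac12e^{2\pi i\alpha}\big),$$
realized in $\mathbb R^3$ by any real-analytic embedding of the solid torus.

**Remark 4.1.** In the coordinates $(\alpha,z)\in\mathbb T\times\mathbb R^2$, the solenoid is resonant, because $\alpha$ is an affine parameter on unstable curves. Theorem 3.1 makes no claim about grids in those coordinates. It also gives no rate of convergence, and does not cover $\dim E^u\ge2$ or maps that are merely smooth.

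## 5. Proofs

The constants $C,c>0$ may change from line to line. They never depend on $n$, on $\epsilon$, or on points of the phase space.

### 5.1. Auxiliary lemmas

Run the stationary two-sided Markov chain defined by $\pi$ and $P$. By (H1), the centres of its cubes stay within $(b-1)\epsilon$ of the orbit of a random point $y\in\Lambda$, for some constant $b$. The law $\nu_\epsilon$ of $y$ is $T$-invariant, and $\nu_\epsilon$ and $\mu_\epsilon$ have the same limits as $\epsilon\to0$.

We say that the chain *follows* $x\in\Lambda$ on a time interval if, at each time $i$ in that interval, the centre of its cube is within $b\epsilon$ of $T^ix$. If $o$ is the centre of some cube, the *phases* of $x$ are
$$\theta^\epsilon_i(x)=(T^ix-o)/\epsilon\in\mathbb T^d .$$
For a function $G$ on $\Lambda\times(\mathbb T^d)^{\ell+1}$, write $G_n(x,\theta)=\sum_{i=0}^{n-1}G(T^ix,\theta_i,\dots,\theta_{i+\ell})$.

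**Lemma 5.1.** *There are $c_0,C_1>0$ such that for every large $\ell$ there is a continuous $G$ as follows. The function $e^G$ is a trigonometric polynomial in the phases, of degree bounded in $x$, and:*

*(a) $G\le\log\lambda_1-2c_0$.*

*(b) For small $\epsilon$ and all $x,n$, the probability of following $x$ on $[0,n]$, given the chain up to time $0$, is at most $C\lambda_n(x)^{-1}\exp G_n(x,\theta^\epsilon(x))$.*

*(c) For all $\theta$ and all $w\in V_1$ based at $x$,*
$$\int_{-1}^1\exp G_n\big(x,(\theta_i+tDT^iw)_i\big)\,dt\le Ce^{C_1n/\ell}.$$

*The constant $C$ may depend on $\ell$.*

*Proof.* Put $A_i=DT(T^ix)$ and $Q=[-\frac12,\frac12)^d$. Let $\psi:\mathbb R^d\to[0,1]$ be continuous, equal to $1$ for $\|z\|\le b$ and to $0$ for $\|z\|\ge b+1$. Define the continuous function
$$W^0(x,\theta)=\sum_{z_i\in\mathbb Z^d-\theta_i}\ \prod_{i=0}^\ell\psi(z_i)\prod_{i=0}^{\ell-1}m\big((z_i+Q)\cap A_i^{-1}(z_{i+1}+Q)\big).$$
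This is a sum, over boundedly many starting cubes, of expectations for the Ulam chain of the linear maps $A_i$. After rescaling by $1/\epsilon$ around $T^ix$, the map $T$ converges to $A_i$ in $C^1$ on bounded sets, uniformly in $x$. So the probability of following $x$ on $[0,\ell]$ is at most $W^0(x,\theta^\epsilon(x))+o(1)$.

Choose $n_0$ so that $DT^{n_0}(x)$ maps at least half of any unit cube outside the ball of radius $b+1+\sqrt d$, for every $x$. The points of that half have boundedly many itineraries through the grids. One itinerary is therefore shared by a set of measure bounded below, and each transition along it has probability bounded below. Thus the linear chain leaves the support of $\psi$ within $n_0$ steps with probability bounded below. This gives $W^0\le Ce^{-c\ell}$, with constants independent of $\ell$.

By Fejér's theorem, choose a continuous $W$ such that
$$W^0+\lambda_+^{-\ell}\le W\le W^0+2\lambda_+^{-\ell}$$
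and $W^{1/\ell}$ is a trigonometric polynomial of bounded degree in the phases. Put $G=\log\lambda_1+\ell^{-1}\log W$. Then (a) holds for large $\ell$.

Let $W_i$ denote $W$ evaluated at time $i$. For each residue class modulo $\ell$, the Markov property bounds the probability in (b) by $C\prod W_i$, the product being over the $i\in[0,n)$ in that class. The geometric mean of these $\ell$ bounds is (b).

For (c), replacing $\theta_i$ by $\theta_i+tDT^iw$ has the same effect as keeping the linear chain fixed and centring the $i$th cutoff at $tDT^iw$. Divide $[-1,1]$ into intervals $J$ with lengths between $1/\lambda_\ell$ and $2/\lambda_\ell$. A given path contributes to only boundedly many $J$, because of the last cutoff. Hence $\sum_J\sup_{t\in J}W\le e^{C_1}$, with $C_1$ independent of $\ell$. Rescaling each $J$ and iterating gives
$$\int_{-1}^1\prod W_i\,dt\le Ce^{C_1n/\ell}/\lambda_n$$
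for each residue class. Hölder's inequality gives (c). ∎

Fix a small $r_0>0$ and a finite Borel partition $\xi$ of $\Lambda$ with diameter less than $r_0$.

**Lemma 5.2.** *If $\nu^*$ is a limit of Ulam measures, then almost every ergodic component of $\nu^*$ has positive entropy.*

*Proof.* Let $E$ be an open Bowen ball of radius $r_0$ and large length $n$. Condition on the chain up to a sufficiently early time. Then $y$ is confined to a bounded unstable arc. Among the points of $E$ on this arc, choose a maximal family of points $z$ that are $r_0$-separated along the arc. Every point of $E$ on the arc is within $C\lambda_-^{-n}$ of one of them.

Let $i(z)<0$ be the last time at which $\lambda_i(z)\le C'\epsilon/r_0$, where $C'$ is a large constant. If the chain follows $z$ on $(-\infty,i(z)]$, then $y$ is within $r_0/3$ of $z$ along the arc. These events are therefore disjoint. If $y$ is within $C\lambda_-^{-n}$ of $z$, then the chain follows $z$ on $(-\infty,i(z)+cn]$.

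Lemma 5.1(a,b) now gives $\nu_\epsilon(E)\le Ce^{-cn}$, and this bound passes to $\nu^*$. The Shannon–McMillan–Breiman theorem, applied to $\xi$, completes the proof. ∎

We next describe how an observable looks from the scale of the grid. Let $\phi$ be Lipschitz and satisfy (2.1). For $v\in V$ based at $x$ and $L\ge1$, put
$$S(v,L)=\int_1^L\sum_{i\in\mathbb Z}\phi(T^ix)\,\mathbf 1\{s\le|DT^iv|<es\}\,\frac{ds}s.$$
Up to a bounded error, this is the sum of $\phi(T^ix)$ over the $i$ with $1\le|DT^iv|<L$. The function $S$ is continuous and invariant under $DT$, and
$$S(v,LL')=S(v,L)+S(v/L,L').$$
Moreover,
$$|S(u_tv,L)-S(v,L)|\le C\ \text{ for }|t|\le1/L,\qquad\int_{-1}^1e^{S(u_tv,L)}dt\le C.\tag{5.1}$$
The first bound is bounded distortion. For the second, we may take $1\le|v|<\lambda_+$. Then $S(u_tv,L)$ is within $C$ of a Birkhoff sum at $\gamma_v(t)$, and we sum (2.1) over its possible lengths.

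The quotient $\hat V=V/DT$ is compact and metrizable, and $u_t$, scalar multiplication and $S$ descend to it. Consider the compact space
$$\Omega=V_1\times(\mathbb T^d)^{\mathbb Z}\times\hat V.$$
We write $\omega=(w,\theta,v)$, and say that $\omega$ lies over the base point $x$ of $w$. Define
$$\sigma\omega=\Big(\frac{DTw}{\lambda_1(x)},\,(\theta_{i+1})_i,\,\frac v{\lambda_1(x)}\Big),\qquad F(\omega)=G(x,\theta_0,\dots,\theta_\ell)+S(v,\lambda_1(x)).$$
The Birkhoff sums of $F$ are $F_n(\omega)=G_n(x,\theta)+S(v,\lambda_n(x))$. We take $\|\phi\|_\infty$ small enough, independently of $\ell$, that
$$F\le\log\lambda_1-c_0.\tag{5.2}$$

For $j\ge1$, the group $\mathbb R^j$ acts on $\Omega$ by
$$r\omega=\Big(w,\ \Big(\theta_i+\sum_{a=1}^jr_ag_a(DT^iw)\Big)_i,\ u_{r_1}v\Big).$$
We have $\sigma^n(r\omega)=(\lambda_n(x)^ar_a)_a\,\sigma^n\omega$. Put $B=[-1,1]^j$ and $B_n(x)=\prod_{a\le j}[-\lambda_n(x)^{-a},\lambda_n(x)^{-a}]$. Finally, define the continuous functions
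$$Z^j_n(x)=\max_{\omega\text{ over }x}\ 2^{-j}\int_Be^{F_n(r\omega)}dr.$$
Clearly $Z_n^{j+1}\le Z_n^j$.

**Lemma 5.3.** *With constants independent of $j$:*

*(a) $|F_n(r\omega)-F_n(\omega)|\le C$ for $r\in B_n(x)$;*

*(b) $Z^j_{n+n'}(x)\le CZ^j_n(x)Z^j_{n'}(T^nx)$ for $n,n'\ge1$.*

*Proof.* By Lemma 2.2, an element of $B_n(x)$ moves $\theta_i$ by at most $\lambda_i/\lambda_n$ for $i\le n$. Together with (5.1), this gives (a).

For (b), translate $r$ by a uniformly distributed element of $B_n(x)$. By (a),
$$\int_Be^{F_{n+n'}(r\omega)}dr\le CZ^j_{n'}(T^nx)\int_{B+B_n(x)}e^{F_n(r\omega)}dr.$$
The diagonal map from $B$ onto $B+B_n(x)$ moves each point by an element of $B_n(x)$. Its Jacobian is at most $\prod_{a\ge1}(1+\lambda_-^{-a})<\infty$. Applying (a) again gives (b). ∎

For a $T$-invariant probability measure $\nu$, we may therefore define
$$\Pi_j(\nu)=\lim_n\frac1n\int\log Z_n^j\,d\nu=\inf_n\frac1n\int\log(CZ_n^j)\,d\nu.\tag{5.3}$$
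The main result follows from three lemmas about these growth rates.

**Lemma 5.4.** *If $\nu^*$ is a limit of Ulam measures, then $\nu^*(\phi)\le\Pi_1(\nu^*)$.*

*Proof.* Fix $n$, and let $w(y)$ be a unit unstable vector at $y$. If $J(y)$ is the least $i$ with $\epsilon\lambda_i(y)\ge1$, then
$$S(\epsilon w(y),\lambda_n(y))=\sum_{J(y)\le i<n+J(T^ny)}\phi(T^iy)+O(1).$$
The sum equals $\sum_{i=0}^{n-1}\phi(T^iy)+\Psi(T^ny)-\Psi(y)$, where $\Psi(y)=\sum_{i=0}^{J(y)-1}\phi(T^iy)$. So its expectation is $n\nu_\epsilon(\phi)$.

Let $x$ be a conditionally independent copy of $y$, given the chain up to time $0$. Put $w=w(x)$ and $\omega=(w,\theta^\epsilon(x),\epsilon w)$. By (H1), $y=\gamma_{\epsilon w}(t)$ for a random $t$ with $|t|\le C$. As $\epsilon\to0$,
$$S(\epsilon w(y),\lambda_n(y))=S(u_t(\epsilon w),\lambda_n(x))+o(1).$$

If $|t-t_0|\le1/\lambda_n(x)$, then the chain follows $\gamma_{\epsilon w}(t_0)$ on $[0,n]$. The phases of this point are $\theta_i^\epsilon(x)+t_0DT^iw+o(1)$. By Lemma 5.1(b) and (5.1), the conditional expectation of $e^{S(\epsilon w(y),\lambda_n(y))}$, given $x$ and the past of the chain, is at most
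$$C\int_{|t_0|\le C}e^{F_n(t_0\omega)}dt_0\le CZ^1_n(x).$$
Jensen's inequality gives $n\nu_\epsilon(\phi)\le\int\log Z_n^1\,d\nu_\epsilon+C$. Let $\epsilon\to0$ and then $n\to\infty$. ∎

**Lemma 5.5 (Adding a derivative).** *If $\nu$ is ergodic with positive entropy and $\Pi_j(\nu)\ge0$, then $\Pi_{j+1}(\nu)=\Pi_j(\nu)$.*

**Lemma 5.6 (Averaging over all derivatives).** *If $\Lambda$ is not resonant, then $\inf_j\Pi_j(\nu)\le C_1/\ell$ for every invariant $\nu$.*

These are proved in §5.3 and §5.4. The first needs an estimate for sums of independent random variables.

Let $X$ be a real random variable with a filtration $(\mathcal F_l)_{l\ge1}$ such that its conditional law given $\mathcal F_l$ is supported in an interval of length $2^{-l}$. Call the level $l$ *$c$-spread* if this conditional law gives mass at most $1/2$ to every interval of length $c2^{-l}$. This is an $\mathcal F_l$-measurable event.

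**Lemma 5.7.** *For $c>0$ and $0<\delta<1/4$ there are $q$ and $\Delta_0$ with the following property. Let $X_1,\dots,X_q$, together with their filtrations, be independent, and let $\Delta\ge\Delta_0$ be an integer. Let $E$ be the event that, for each $k$, at most $\delta\Delta$ of the levels $l\le\Delta$ fail to be $c$-spread for $X_k$. Then every interval $I$ of length $2^{-\Delta}$ satisfies*
$$\mathbb P\Big(E,\ \sum_kX_k\in I\Big)\le2^{-(1-3\delta)\Delta}.$$

*Proof.* Take $q=4^\beta$ with $\beta$ a large integer. Put $X=\sum X_k$, let $\mathcal F_l$ be the joint filtration, and let $M_l=\mathbb E(X\mid\mathcal F_l)$. Let $E_l$ be the event that level $l$ is $c$-spread for at least half of the variables.

The Kolmogorov–Rogozin inequality [22] says that if $N$ of the summands in an independent sum give mass at most $1/2$ to every interval of length $h$, then the sum gives such intervals mass at most $C/\sqrt N$. So on $E_l$, an interval of length $2^{-l}$ has conditional probability at most $C2^{-\beta}$ for $X$. Here and below $C$ depends only on $c$. Hoeffding's inequality [13] gives
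$$\mathbb P\big(|X-M_l|\ge u2^{\beta-l}\mid\mathcal F_l\big)\le2e^{-2u^2}.$$

Fix levels $l_1<l_2<\dots$ in one residue class modulo $\beta$. Let $Q_i$ be the supremum of $\mathbb P(X\in I,\,E_{l_1}\cap\dots\cap E_{l_i})$ over intervals $I$ of length $2^{-l_i}$. Hoeffding's inequality with $u=1$ shows that every interval $J$ of length $2^{\beta-l_i}$ satisfies
$$\mathbb P(M_{l_i}\in J,\ E_{l_1}\cap\dots\cap E_{l_i})\le6Q_{i-1}.$$
Summing over a partition of $\mathbb R$ into such intervals, we obtain
$$Q_i\le CQ_{i-1}\sum_{u=0}^\infty\min(2^{-\beta},e^{-2u^2})\le C\sqrt\beta\,2^{-\beta}Q_{i-1}.$$

On $E$, the event $E_l$ fails for at most $2\delta\Delta$ levels. So it holds for at least $(1-2\delta)\Delta/\beta$ levels in some residue class. A union bound over the possible sets of levels bounds the probability in the lemma by
$$\beta\,2^{\Delta/\beta+1}\big(C\sqrt\beta\,2^{-\beta}\big)^{(1-2\delta)\Delta/\beta-1}.$$
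Choose $\beta$ large, and then $\Delta_0$ large. ∎

### 5.2. Proof of the main result

Suppose that $\Lambda$ is not resonant and that some limit $\nu^*$ of Ulam measures differs from $\mu$. Choose a Lipschitz function with $\mu(\phi)<0<\nu^*(\phi)$, and scale it so that (2.1) and (5.2) hold. Then choose $\ell$ with $C_1/\ell<\nu^*(\phi)$.

By dominated convergence, $\Pi_1(\nu^*)$ is the average of $\Pi_1$ over the ergodic components of $\nu^*$. Lemmas 5.2 and 5.4 therefore give a component $\nu$ with positive entropy and $\Pi_1(\nu)\ge\nu^*(\phi)$. By Lemma 5.5, $\Pi_j(\nu)\ge\nu^*(\phi)$ for every $j$. This contradicts Lemma 5.6, and proves the first assertion.

Parts (II) and (III) now follow from Lemma 2.4(1,2). Anosov diffeomorphisms of $\mathbb T^2$ are transitive, so (I) follows from Lemma 2.4(3) and Lemma 3.2. ∎

### 5.3. Proof of Lemma 5.5

Put $\Pi=\Pi_j(\nu)$ and $\chi=\int\log\lambda_1\,d\nu$. We write $\mathsf H$, $\mathsf h$, $\mathsf I$ and $\mathsf D$ for Shannon entropy, differential entropy, mutual information and relative entropy. Besides the chain rule, convexity and lower semicontinuity of $\mathsf D$, we use the inequality
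$$\mathbb P(E)\log\frac1{\mathbb Q(E)}\le\mathsf D(\mathbb P\|\mathbb Q)+\log2.\tag{5.4}$$
"With high probability" means with probability tending to $1$ as $n\to\infty$.

The plan is to build a $\sigma$-invariant measure that realizes $\Pi$, and two random moves that preserve it. One move acts by $\mathbb R^j$, and the other slides $x$ slightly along its unstable manifold. Since the derivative of $g_j$ along that manifold is $(j+1)g_{j+1}$, alternating the moves produces a random displacement in the $(j+1)$st direction.

**Step 1: the move by $\mathbb R^j$.** Fix $N$, and draw $x$ from $\nu$. Choose measurably a point $\omega^*$ over $x$ attaining $Z_N^j(x)$. Draw $r\in B$ with density proportional to $e^{F_N(r\omega^*)}$.

Let $\mathcal R_i$ be the dyadic box containing $r$ whose $a$th side has length in $(\lambda_i(x)^{-a}/2,\lambda_i(x)^{-a}]$, and put
$$d_i=\mathbb E\log\frac{\mathbb P(\mathcal R_i\mid x)}{2^{-j}m(\mathcal R_i)}.$$
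Relative entropy decreases under coarsening, so
$$0\le d_i\le\mathbb EF_N(r\omega^*)-\int\log Z_N^j\,d\nu.$$

Draw $i$ uniformly from $\{0,\dots,N-1\}$. Let $r'$ be a conditionally independent copy of $r$, given $(x,i,\mathcal R_i)$. Put
$$\omega=\sigma^i(r\omega^*),\qquad s=\big(\lambda_i(x)^a(r_a'-r_a)\big)_a\in B.$$
Then $s\omega$ has the same law as $\omega$.

For $n\ge1$, the *$n$-smoothing* $\tilde s$ of $s$ is obtained by adding a uniformly distributed element of the box $B_n$ at the base point of $\omega$. Given $(x,i,r)$, the density of $\tilde s$ at the sampled value is at most $Cm(\mathcal R_i)/m(\mathcal R_{i+n})$ times the conditional mass of boundedly many boxes of generation $i+n$ around $r'$. By Jensen's inequality, keeping only the box containing $r'$ changes the expected logarithm by at most a constant. Hence
$$-\mathsf h(\tilde s\mid\omega)\le\frac1N\sum_{i<N}(d_{i+n}-d_i)+C\le n\Big(\mathbb EF(\omega)-\frac1N\int\log Z_N^j\,d\nu\Big)+C.$$

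Let $N\to\infty$ along a subsequence on which the law of $(\omega,s)$ converges. From now on $(\omega,s)$ has the limit law. The law of $\omega$ is $\sigma$-invariant, projects to $\nu$, and equals the law of $s\omega$. Write $\bar F=\mathbb EF(\omega)$. By lower semicontinuity, for every $n$,
$$-\mathsf h(\tilde s\mid\omega)\le n(\bar F-\Pi)+C.\tag{5.5}$$

Put $\hat Z_n(\omega)=\int_{2B}e^{F_n(r\omega)}dr$, and let $Q_n^\omega$ be the probability measure on $2B$ with density $e^{F_n(r\omega)}/\hat Z_n(\omega)$. Lemma 5.3(a) gives $\mathbb EF_n(\tilde s\omega)=n\bar F+O(1)$. So (5.5) implies
$$0\le\mathbb E\,\mathsf D\big(\operatorname{law}(\tilde s\mid\omega)\,\|\,Q_n^\omega\big)\le\mathbb E\log\hat Z_n(\omega)-n\Pi+C.$$
On the other hand, $\hat Z_n\le CZ_n^j$, and $n^{-1}\log Z_n^j\to\Pi$ in $L^1(\nu)$ by Kingman's theorem. Therefore the relative entropy above is $o(n)$, and
$$n^{-1}\log\hat Z_n(\omega)\to\Pi\quad\text{in }L^1.\tag{5.6}$$

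If $s_j=0$, then $|\tilde s_j|\le1/\lambda_n$. By (5.2), the latter event has $Q_n^\omega$-probability at most $Ce^{-c_0n}/\hat Z_n(\omega)$. Since $\Pi\ge0$, this is exponentially small with high probability. By (5.4),
$$s_j\ne0\quad\text{almost surely}.\tag{5.7}$$

**Step 2: the move along the unstable manifold.** Let $\eta>0$ be small. Take finite Borel partitions of $V_1$, $\mathbb T^d$ and $\hat V$ with diameter less than $\eta$, the first refining $\xi$. Let $\alpha_0(\omega)$ record the cells containing $w$, $\theta_0$ and $v$, and put $\alpha_i=\alpha_0\circ\sigma^i$. Let $\xi_i$ record the cell of $\xi$ containing $T^ix$. Let $\mathcal A_i$ and $\mathcal X_i$ be the $\sigma$-algebras generated by $(\alpha_l)_{l\le i}$ and by $(\xi_l)_{l\le i}$.

If $\omega$ and $\omega'$ lie in one atom of $\mathcal A_0$, then
$$w'=\kappa u_\rho w,\qquad v'=\kappa'u_tv$$
for unique small values of $\rho,t,\kappa-1,\kappa'-1$. For $w$ this is (H1). For $v$, lift the two backward sequences in $\hat V$ to nearby vectors of norm comparable to $1$. The projection $V\to\hat V$ is locally injective, so each step applies the same bounded power of $T^{-1}$ to both base points. Their backward orbits therefore stay close, and (H1) applies again.

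Put $\tau(\omega,\omega')=\log(\kappa'/\kappa)$. This quantity is additive on triples in an atom. It is unchanged by $\sigma$ for pairs in one atom of $\mathcal A_1$, because $\sigma$ multiplies $\kappa$ and $\kappa'$ by the same factor. Let $\tau_0(\omega)$ be the conditional mean of $\tau(\cdot,\omega)$ over the $\mathcal A_0$-atom of $\omega$. Then $\tau_0$ is bounded, $\tau(\omega,\omega')=\tau_0(\omega')-\tau_0(\omega)$, and $\tau_0\circ\sigma-\tau_0$ is $\mathcal A_1$-measurable.

Let $\mathcal B_0$ be generated by $\mathcal A_0$ and $\tau_0$, and put $\mathcal B_N=\sigma^{-N}\mathcal B_0$. Pulling back from time $N\ge0$ shows that two points in one atom of $\mathcal B_N$ satisfy
$$w'=\kappa u_\rho w,\qquad v'=\kappa u_tv,\qquad|\rho|+|t|+|\kappa-1|\le C/\lambda_N(x),\tag{5.8}$$
and their phases at times $i\le N$ differ by at most $\eta$. The bound on $\kappa$ holds because $w$ and $w'$ are unit vectors.

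We claim that
$$\mathsf I(\xi_1,\dots,\xi_N;\mathcal B_0\mid\mathcal X_0)=o(N).\tag{5.9}$$
Let $h_\alpha$ be the entropy rate of $(\alpha_i)$, and put $\tau^*=\lfloor2^l\tau_0\rfloor$. Given $\mathcal A_N$ and $\tau^*$, the variable $\tau^*\circ\sigma^N$ takes at most two values. By the chain rule and stationarity,
$$kNh_\alpha-\mathsf H(\tau^*)\le\mathsf H(\alpha_1,\dots,\alpha_{kN}\mid\mathcal A_0,\tau^*)\le k\big(\mathsf H(\alpha_1,\dots,\alpha_N\mid\mathcal A_0,\tau^*)+\log2\big).$$
Let $k\to\infty$ and then $l\to\infty$. This gives $\mathsf H(\alpha_1,\dots,\alpha_N\mid\mathcal B_0)\ge Nh_\alpha-\log2$, and hence $\mathsf I(\alpha_1,\dots,\alpha_N;\mathcal B_0)=o(N)$. Since $\mathcal X_0\subset\mathcal B_0$, the claim follows.

**Step 3: alternating the moves.** Suppose that $\Pi_{j+1}(\nu)=\Pi-3\delta$ with $\delta>0$. Step 4 will specify an integer $q$ that does not depend on $\eta$ or $n$. We choose $\eta$ after $q$, and then let $n\to\infty$. Put
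$$N_1=4(j+1)n,\qquad N_2=6(j+1)n.$$

Draw $\omega^0$ with the law of $\omega$. For $k=1,\dots,q$, do the following with fresh randomness.

1. Draw $\hat\omega^k$ from the conditional law on the $\mathcal B_{N_1}$-atom of $\omega^{k-1}$. Let $w^k$ be its unit vector and $x^k$ its base point.
2. Draw $\tilde x^k$ from the conditional measure of $\nu$ on the $\mathcal X_{N_2}$-atom of $x^k$.
3. Draw $s^k$ from the conditional law of $s$ given $\omega=\hat\omega^k$, and let $\tilde s^k$ be its $4n$-smoothing.
4. Put $\omega^k=s^k\hat\omega^k$.

All $\hat\omega^k$ and $\omega^k$ have the law of $\omega$. All $x^k$ and $\tilde x^k$ have law $\nu$ and lie in the $\mathcal X_{N_1}$-atom of $x^0$. On that atom, define the coordinate $\rho(x)$ by $x=\gamma_{w^0}(\rho(x))$. Put
$$\Sigma_k=\sum_{l\le k}\tilde s^l\in\mathbb R^j,\qquad\varrho_k=(j+1)\sum_{l\le k}\tilde s_j^l\,\rho(\tilde x^l)\in\mathbb R.$$

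With high probability, $\lambda_i(x)=e^{i\chi+o(n)}$ for all $0\le i\le N_2$ and for each of these base points. We work on this event, and write $\lambda_i=\lambda_i(x^0)$ and $\beta=1/\lambda_{N_1}$.

By (5.8), $w^k=\kappa u_\rho w^0$ with $\rho=\rho(x^k)=O(\beta)$ and $\kappa=1+O(\beta)$. For $0\le i\le5n+\ell$, abbreviate $g_a=g_a(DT^iw^0)$. By (2.2),
$$g_a(DT^iw^k)=\kappa^a\sum_{a'\ge a}\binom{a'}a\rho^{a'-a}g_{a'}.$$
Hence the shift of the $i$th phase produced by $s^k$ is
$$s_1^kg_1+\sum_{a=2}^j\big(s_a^k+O(\beta)\big)g_a+(j+1)\tilde s_j^k\rho(\tilde x^k)\,g_{j+1}+o(1),\tag{5.10}$$
where the coefficients of the $g_a$ do not depend on $i$. By Lemma 2.2, the errors absorbed in $o(1)$ are as follows. The last column bounds their exponential growth rates, in units of $n\chi$.

| Source of error | Size | Rate |
|---|---|---|
| replacing $\kappa$ by $1$ in the coefficient of $g_1$ | $\beta\lambda_i$ | $1-4j$ |
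| dropping all $a'\ge j+2$, and the $O(\beta^2)$ part of the coefficient of $g_{j+1}$ | $\beta^2\lambda_i^{j+2}$ | $2-3j$ |
| replacing $s_j^k$ by $\tilde s_j^k$ in the coefficient of $g_{j+1}$ | $\beta\lambda_{4n}^{-j}\lambda_i^{j+1}$ | $1-3j$ |
| replacing $x^k$ by $\tilde x^k$ | $\lambda_i^{j+1}/\lambda_{N_2}(x^k)$ | $-1-j$ |

Similarly, for $r\in3B_{4n}(x^0)$, the difference between $\sum r_ag_a(DT^iw^k)$ and $\sum r_ag_a$ has rate at most $1-3j$. All these rates are negative.

Let $R^k\in\mathbb R^j$ be the sum, over the first $k$ moves, of the coefficients of $g_1,\dots,g_j$ in (5.10). Then $R^k-\Sigma_k\in CB_{4n}(x^0)$. For $0\le i\le5n$ and $r\in3B_{4n}(x^0)$, compare the points
$$\sigma^i(r\omega^k)\quad\text{and}\quad\sigma^i\big((R^k+r,\varrho_k)\,\omega^0\big),$$
where the second uses the action of $\mathbb R^{j+1}$. By (5.8), their $V_1$ and $\hat V$ coordinates are $o(1)$ apart. By (5.10), their phases at times $0,\dots,\ell$ differ by at most $q\eta+o(1)$. Since $F$ is uniformly continuous,
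$$\Big|F\big(\sigma^i(r\omega^k)\big)-F\big(\sigma^i((R^k+r,\varrho_k)\omega^0)\big)\Big|\le\eta',\tag{5.11}$$
where $\eta'\to0$ as $\eta\to0$ with $q$ fixed.

The vector $(R^k-\Sigma_k,\varrho_k)$ lies in the $(j+1)$-dimensional box $B_{4n-o(n)}(x^0)$. So Lemma 5.3(a), (5.11) and the boundedness of $F$ give
$$\mathbb EF_{4n}(\Sigma_k\omega^0)\ge4n(\bar F-\eta')-o(n).\tag{5.12}$$

Let $\mathbb P$ be the joint law of $(\omega^0,\tilde x^1,\tilde s^1,\dots,\tilde x^q,\tilde s^q)$. Define a second law $\mathbb Q$ as follows. The point $\omega^0$ has the same law as before. Given the preceding variables, $\tilde x^k$ is drawn from the conditional measure of $\nu$ on the $\mathcal X_{N_1}$-atom of $x^0$, and $\tilde s^k$ is drawn from $Q_{4n}^{\Sigma_{k-1}\omega^0}$. Under $\mathbb Q$, the $\tilde x^k$ are independent given $\omega^0$ and all the $\tilde s^k$.

We bound $\mathsf D(\mathbb P\|\mathbb Q)$ by the chain rule. By convexity, each term can only increase if we condition on more of the earlier construction. By (5.9), each $\tilde x^k$ contributes $o(n)$. By (5.5) and (5.12), each $\tilde s^k$ contributes at most
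$$-\mathsf h(\tilde s^k\mid\hat\omega^k)-\mathbb EF_{4n}(\Sigma_k\omega^0)+\int\log(CZ^j_{4n})\,d\nu\le4\eta'n+o(n).$$
Therefore
$$\mathsf D(\mathbb P\|\mathbb Q)\le4q\eta'n+o(n).\tag{5.13}$$

**Step 4: an event that separates $\mathbb P$ from $\mathbb Q$.** Put
$$a_k=(j+1)\lambda_{4n}^{j+1}\tilde s^k_j,\qquad X_k=a_k\,\rho(\tilde x^k),\qquad X=\sum_kX_k=\lambda_{4n}^{j+1}\varrho_q.$$
Let $\bar\omega=\sigma^{4n}(\Sigma_q\omega^0)$. For a large constant $C'$ depending on $q$, define
$$J(\varrho)=\int_{C'B}e^{F_n((r,\varrho)\bar\omega)}dr.$$
This function depends only on $\omega^0$ and the $\tilde s^k$.

Take $\eta'<\delta$. Apply (5.6) to $\sigma^{4n}\omega^q$, and use (5.11) for $4n\le i<5n$. With high $\mathbb P$-probability,
$$J(X)\ge e^{n(\Pi-\delta)}\quad\text{and}\quad|X|\le e^{\delta n/2}.\tag{5.14}$$

Few real numbers satisfy (5.14). Indeed, with high probability the integral of $J$ over any unit interval is at most
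$$CZ_n^{j+1}(T^{4n}x^0)\le e^{n(\Pi-3\delta)+o(n)}.$$
By Lemma 5.3(a), $J$ varies by a bounded factor on intervals of length $\lambda_n(T^{4n}x^0)^{-j-1}$. Put $\Delta=\lfloor(j+1)\chi n/\log2\rfloor$. It follows that, with high $\mathbb P$-probability:

* **(A)** $X$ lies in a union of at most $2^\Delta e^{-\delta n}$ intervals of length $2^{-\Delta}$, and this union is determined by $\omega^0$ and the $\tilde s^k$.

We now prepare to apply Lemma 5.7. Choose $\delta'\in(0,1/4)$ with $6\delta'(j+1)\chi\le\delta$. Since $\xi$ generates and $\nu$ is ergodic with positive entropy, the conditional measures of $\nu$ given $\mathcal X_0$ have no atoms. Let $\Lambda_c$ be the set of points at which this conditional measure gives mass at most $1/2$ to every set of diameter at most $c$. Then $\nu(\Lambda_c)\to1$ as $c\to0$.

On an atom of $\mathcal X_i$ with $i\ge N_1$, the function $\lambda_i(\cdot)$ is comparable to its conditional mean $\bar\lambda_i$. Also, $|\rho(x)-\rho(x')|$ is comparable to $\operatorname{dist}(T^ix,T^ix')/\bar\lambda_i$. So $X_k$ ranges over an interval of length at most $C_2|a_k|/\bar\lambda_i$ on the atom. These constants depend only on $T$ and $\xi$.

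Let $i(l)$ be the first $i\ge N_1$ with $C_2|a_k|/\bar\lambda_i\le2^{-l}$. Equip $X_k$ with the stopped filtration $\mathcal X_{i(l)}$ of $\tilde x^k$. If $i(l)>N_1$ and $T^{i(l)}\tilde x^k\in\Lambda_c$, then level $l$ is $c'$-spread for the conditional law of $X_k$ under $\mathbb Q$, where $c'$ is a fixed multiple of $c$.

By (5.7), $|a_k|=e^{N_1\chi+o(n)}$ with high $\mathbb P$-probability. In that case $i(l)=N_1$ for only $o(n)$ levels, and $i(\Delta)\le N_2$. Each $i>N_1$ equals $i(l)$ for boundedly many $l$. Under $\mathbb P$, the point $\tilde x^k$ has law $\nu$. So by the ergodic theorem, if $c$ is small enough in terms of $\delta'$, then with high $\mathbb P$-probability:

* **(B)** For each $k$, at most $\delta'\Delta$ of the levels $l\le\Delta$ fail to be $c'$-spread.

The choice of $c$ does not involve $q$ or $\eta$. Let $q$ be given by Lemma 5.7 for $c'$ and $\delta'$. Apply that lemma under $\mathbb Q$, conditionally on $\omega^0$ and the $\tilde s^k$. It gives
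$$\mathbb Q(\text{A and B})\le2^\Delta e^{-\delta n}\,2^{-(1-3\delta')\Delta}\le e^{-\delta n/2}.$$
But $\mathbb P(\text{A and B})\to1$. By (5.4) and (5.13), $\delta/2\le4q\eta'$. This is false for small $\eta$. ∎

### 5.4. Proof of Lemma 5.6

Fix $\delta>0$. Let $H$ be $\ell+1$ times a bound on the degree of $e^G$ in each variable. Since $\Lambda$ is not resonant, there are arbitrarily large $n$ for which (2.3) has no solution. For such an $n$, let $n_0$ be least with $\lambda_-^{n_0}\ge2e^{\delta n}$, and put $N=n_0+n-\ell+1$.

Fix $x$ and a point $\omega$ over $x$. Let $U(r)$ be the product of the factors $e^G$ at times $n_0,\dots,N-1$, evaluated at $r\omega$. It differs from $e^{G_N}$ by a factor of at most $e^{C\delta n}$. It is a finite linear combination of the characters
$$\exp\Big(2\pi i\sum_ar_a\lambda_{n_0}(x)^a\vartheta_a\Big).$$
Here the $\vartheta_a$ correspond to the unit vector $DT^{n_0}w/\lambda_{n_0}(x)$ and to some $\mathbf k\in(\mathbb Z^d)^{n+1}$ with entries bounded by $H$.

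Selberg's majorants [25] provide integrable functions $\psi_a\ge\frac12\mathbf 1_{[-1,1]}$ with $\int\psi_a=1+2^{-a-1}$, whose Fourier transforms vanish outside $[-2^a,2^a]$. Put
$$\bar U(r_1)=\int U(r)\prod_{a=2}^j\psi_a(r_a)\,dr_2\cdots dr_j\ \ge0.$$
A character survives this integration only if
$$|\vartheta_a|\le(2/\lambda_{n_0}(x))^a\le e^{-a\delta n}\quad\text{for }2\le a\le j.$$
There are finitely many $\mathbf k$. So for $j$ large, depending only on $x$ and $n$, every surviving character satisfies $|\vartheta_a|\le e^{-a\delta n}$ for all $a\ge2$. It must then have $|\vartheta_1|<e^{\delta n}$. Hence the frequencies of $\bar U$ are bounded by $Y=e^{C\delta n}$.

By Lemma 5.1(c), the integral of $\bar U$ over any interval of length $2$ is at most $Ce^{C_1N/\ell+C\delta n}$, uniformly in $j$. Let $\varphi$ be a Schwartz function whose Fourier transform equals $1$ on $[-1,1]$. Then $\bar U$ equals its convolution with $Y\varphi(Y\cdot)$. Since $\bar U\ge0$, its supremum is at most $CY$ times the preceding bound.

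Multiply by $e^{S(u_{r_1}v,\lambda_N(x))}$, integrate over $|r_1|\le1$, and use (5.1). We obtain
$$\lim_{j\to\infty}Z_N^j(x)\le Ce^{C_1N/\ell+C\delta n}\quad\text{for every }x.$$
The constant in (5.3) does not depend on $j$. So dominated convergence gives
$$\inf_j\Pi_j(\nu)\le\frac{C_1}\ell+\frac{C\delta n+C}N.$$
Let $n\to\infty$ and then $\delta\to0$. ∎

### 5.5. Proof of Lemma 2.4

Let $(w_n,\mathbf k_n)$ satisfy (2.3), let $\Theta_n$ be the corresponding function, and put $R=e^{\delta n}$. The function $\Theta_n$ is analytic on $\mathbb R$, so it equals its Taylor series for $|t|<R$. Hence
$$|\Theta_n(t)-\vartheta_1t|\le2(t/R)^2\quad\text{for }|t|\le R/2,\qquad|\vartheta_1|\ge R.\tag{5.15}$$

**(1)** If $M=\mathbb R^d$, then $|\Theta_n|\le Cn$ because $\Lambda$ is bounded. This contradicts (5.15) at $t=1$.

**(2)** Pass to a subsequence on which $w_n\to w$. Suppose that a local stable holonomy carries a short arc $\gamma_w([t_1,t_2])$ into the same unstable manifold, sending $\gamma_w(t)$ to $\gamma_w(\psi(t))$. The corresponding holonomies $\psi_n$ for $w_n$ converge to $\psi$.

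The forward images of two arcs related by such a holonomy approach each other exponentially. So the increments of $\Theta_n$ along the two arcs differ by at most $CH$. Dividing by $\vartheta_1$ and using (5.15), we get
$$\psi(t_2)-\psi(t_1)=t_2-t_1.\tag{5.16}$$
Cover $\Lambda$ by finitely many product neighbourhoods. By (5.16) and (H2), the speed $|\gamma_w'|$ is bounded above and away from zero on all of $\mathbb R$.

Let $x$ be the base point of $w$, and take a periodic orbit with unstable exponent $\chi'$. By (H2), an unstable arc of bounded length around $T^{-i}x$ contains a point $z$ of the local stable manifold of this orbit. The speed of $\gamma_w$ at $T^iz$ is comparable to $e^{i\chi'}/\lambda_i(T^{-i}x)$. Hence
$$\chi'=\lim_i\frac1i\log\lambda_i(T^{-i}x),$$
which does not depend on the periodic orbit.

**(3)** By the Franks–Manning theorem [14], $h\circ T=A\circ h$, where $A$ is a hyperbolic automorphism and $h$ is a bi-Hölder homeomorphism homotopic to the identity. Write $h^{-1}(y)=y+f(y)$ with $f=(f_1,f_2):\mathbb T^2\to\mathbb R^2$. Let $\mathbf e^u,\mathbf e^s$ be the eigenvectors of $A$.

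With $w$ as in (2), write $h(\gamma_w(t))=h(x)+\varphi(t)\mathbf e^u$. If $z=z^u\mathbf e^u+z^s\mathbf e^s\in\mathbb Z^2$ has small $z^s$, then translation by $z^u\mathbf e^u$ is a local stable holonomy of this line. By (5.16), $\varphi^{-1}(u+z^u)-\varphi^{-1}(u)$ does not depend on $u$. Such vectors $z$ generate $\mathbb Z^2$, whose unstable coordinates are dense in $\mathbb R$. So $\varphi$ is linear.

The curve $\gamma_w$ is dense, and its speed is bounded above and below. By continuity, every $w'\in V_1$ satisfies $h(\gamma_{w'}(t))=y_0+\kappa t\mathbf e^u$ for some $y_0$ and some $\kappa$ with $C^{-1}\le|\kappa|\le C$.

For a sequence $\mathbf k$, put
$$z_{\mathbf k}=\sum_i(A^i)^{\mathsf T}k_i\in\mathbb Z^2,\qquad f_{\mathbf k}=\sum_ik_i\cdot f\circ A^i.$$
For $\mathbf k=\mathbf k_n$ and every large $n$, we then have $|f_{\mathbf k}|\le Cn$ and
$$\Theta_n(t)=\kappa t\,z_{\mathbf k}\cdot\mathbf e^u+f_{\mathbf k}(y_0+\kappa t\mathbf e^u)-f_{\mathbf k}(y_0).$$
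Taking $t=R/2$ in (5.15) gives $|\vartheta_1-\kappa z_{\mathbf k}\cdot\mathbf e^u|\le Cn/R$. In particular $z_{\mathbf k}\ne0$. It also follows that $f_{\mathbf k}$ varies by at most $Cn/\sqrt R$ on the segment $|t|\le\sqrt R$.

Every point of $\mathbb T^2$ is joined to this segment by a stable segment of length at most $C/\sqrt R$. Along stable lines, $f_{\mathbf k}$ is Hölder uniformly in $n$. So the oscillation of $f_{\mathbf k}$ on $\mathbb T^2$ is at most $Ce^{-cn}$.

We turn these approximate relations into an exact one by a determinant argument, in the spirit of Borel's rationality criterion. Subtract the means from $f_1$ and $f_2$, and let $\mathcal Ug=g\circ A$. Identify $\mathbf k_n$ with a nonzero pair of integer polynomials $(a_n,b_n)$. Then
$$\|a_n(\mathcal U)f_1+b_n(\mathcal U)f_2\|_{L^2}\le Ce^{-cn}.\tag{5.17}$$

Let $g\ne0$ be a Hölder function with mean zero. Its correlations decay exponentially, so its spectral density $\mathfrak s$ is analytic on the unit circle, and $\log\mathfrak s$ is integrable. A nonzero integer polynomial $a$ has Mahler measure at least $1$. By Jensen's inequality,
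$$\|a(\mathcal U)g\|_{L^2}^2=\int|a|^2\mathfrak s\ge\exp\int\log\mathfrak s>0,\tag{5.18}$$
and this lower bound does not depend on $a$.

If $f$ is constant, then $h$ is analytic. Otherwise, put $D_n=a_nb_{n+1}-a_{n+1}b_n$. By (5.17), $\|D_n(\mathcal U)f_i\|_{L^2}\le Cne^{-cn}$ for $i=1,2$. So (5.18) forces $D_n=0$ for all large $n$.

By unique factorization, the pairs $(a_n,b_n)$ are then nonzero polynomial multiples of one coprime pair, which corresponds to a finite sequence $\mathbf k$. We have $z_{\mathbf k}\ne0$, since $z_{\mathbf k_n}\ne0$. By (5.17) and (5.18), $f_{\mathbf k}$ is constant. Hence
$$z_{\mathbf k}\cdot h(x)=\sum_ik_i\cdot T^ix+\text{const}\pmod1$$
is analytic. So is $(A^{\mathsf T}z_{\mathbf k})\cdot h=z_{\mathbf k}\cdot h\circ T$. The vectors $z_{\mathbf k}$ and $A^{\mathsf T}z_{\mathbf k}$ are linearly independent, so $h$ is analytic in this case too. The measure $|\det Dh|\,dm$ is therefore a $T$-invariant probability measure. ∎

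### 5.6. Proof of Lemma 3.2

By the Livšic–Sinai theorem [6, Theorem 4.14], $T$ has a positive Hölder invariant density. So $\log|\det DT|=g\circ T-g$ for some Hölder function $g$.

Let $\rho_\epsilon$ be the density of $\mu_\epsilon$. It is constant on cubes, and $T_*\mu_\epsilon$ and $\mu_\epsilon$ give each cube the same mass. Hence they give the same integral to $\log\rho_\epsilon$. A change of variables yields
$$\mathsf D(T_*\mu_\epsilon\|\mu_\epsilon)=-\int\log|\det DT|\,d\mu_\epsilon=\mu_\epsilon(g)-T_*\mu_\epsilon(g)\le C\epsilon^{2\alpha}$$
for some $\alpha>0$. By Pinsker's inequality, $\|T_*\mu_\epsilon-\mu_\epsilon\|_{TV}\le C\epsilon^\alpha$.

Let $\phi$ satisfy (2.1). Since $\rho_\epsilon\le\epsilon^{-2}$, Jensen's inequality gives
$$\sum_{i=0}^{n-1}\mu_\epsilon(\phi\circ T^i)\le\log(C\epsilon^{-2}).$$
Therefore $\mu_\epsilon(\phi)\le Cn\epsilon^\alpha+n^{-1}\log(C\epsilon^{-2})$. Taking $n=\lceil\epsilon^{-\alpha/2}\rceil$ shows that every limit $\nu^*$ of Ulam measures has $\nu^*(\phi)\le0$. By (H3), this holds for every Lipschitz $\phi$ with $\mu(\phi)<0$. Hence $\nu^*=\mu$. ∎
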